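\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\tX}{\tilde X}
\newcommand{\db}{\bar\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\begin{document}

\title[K\"ahler groups and $L^p$ spaces]{Restrictions on the actions of a K\"ahler group on $L^p$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Hodge theory in degree one on a compact K\"ahler manifold remains valid when Hilbert space coefficients are replaced by an $L^4$ space, commutative or not. It fails for every larger exponent. The main application is a restriction on K\"ahler groups with Kazhdan's property (T): every affine isometric action of such a group on an $L^p$ space with $1<p<4$ has a fixed point. At $p=4$, a fixed point free action without almost invariant vectors comes from holomorphic maps of the universal cover to the ball in $\C^2$.
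\end{abstract}

\maketitle

The problem behind this paper is to tell which groups are K\"ahler, that is, fundamental groups of compact K\"ahler manifolds. Many of the known obstructions rest on Hodge theory in degree one with unitary coefficients. This is true of the parity test, and of the theorems of Gromov \cite{gromov} and Arapura, Bressler and Ramachandran \cite{abr} on free products and their extensions. These are among the results that Arapura \cite{arapura} carried over to positive characteristic. By work of Mok \cite{mok} and Korevaar and Schoen \cite{ks}, the coefficients can be any Hilbert space. But for a Kazhdan group, meaning one with property (T), all of this cohomology vanishes. If the group has no infinite linear representation, then nonabelian Hodge theory says nothing either. We give an obstruction that applies to such groups. We work over $\C$ with the discrete fundamental group, and $p$ is always an exponent.

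A finitely generated group $H$ has a critical exponent $p_H$: it has an affine isometric action with unbounded orbits on some $L^p$ space exactly when $p\ge p_H$ \cite{ms}. Property (T) is equivalent to $p_H>2$ \cite{bfgm,ms}. Our first main result (theorem~\ref{thm:main}) implies that
\[
p_H\ge 4
\]
if the Kazhdan group $H$ is K\"ahler, or is the quotient of a K\"ahler group by a finitely generated normal subgroup. We exhibit a Kazhdan group without infinite linear representations that fails this test. The theorem itself does not assume property (T). For any trace preserving action, it says that vanishing of $H^1$ with $L^2$ coefficients forces every cocycle with values in $L^4\cap L^6$ to be trivial. It therefore also applies to Schatten classes and Fredholm modules. The second main result (theorem~\ref{thm:ball}) explains the number $4$. At this exponent, actions come from holomorphic maps to the complex hyperbolic plane.

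Both results follow from the fact that equivariant harmonic maps into $L^4$ are pluriharmonic (theorem~\ref{thm:hodge}). We start from the $\partial\db$ formula of Siu \cite{siu} and Sampson \cite{sampson}. For a map into $L^4$ its terms lie in $L^2$, where there is no trace with which to integrate them. Instead we solve a Poisson equation in $L^2$ and apply the Hodge--Riemann relations there. The use of these relations for forms that are not closed is in the spirit of Forn{\ae}ss and Sibony \cite{fs}. The exponent $4$ cannot be raised in theorems~\ref{thm:hodge} and~\ref{thm:main}. We do not know whether it is optimal in the bound for $p_H$.

\section{Preliminaries}

Let $X$ be a compact connected K\"ahler manifold of dimension $n$, with K\"ahler form $\omega$, fundamental group $G$ and universal cover $\tX$. We assume $n\ge2$, since $X\times\mathbb P^1$ has the same fundamental group. Put $\omega_k=\omega^k/k!$. Functions are integrated against $\omega_n$. Pointwise calculations are made in coordinates for which $\omega=i\sum dz_j\wedge d\bar z_j$ at the given point. We write a $(1,1)$-form as $\phi=i\sum\phi_{jk}\,dz_j\wedge d\bar z_k$, and set
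\[
\Lambda\phi=\sum\phi_{jj},\qquad \Delta=\Lambda\, i\partial\db .
\]

Let $M$ be a von Neumann algebra with a normal faithful semifinite trace $\tau$, and write $L^p=L^p(M,\tau)$; see \cite{px}. The main examples are the usual spaces $L^p(\Omega,\mu)$ of a standard $\sigma$-finite measure space, and the Schatten classes $S_p(\cH)$, for which $M=B(\cH)$. We will use H\"older's inequality, interpolation, and the identities $\tau(xy)=\tau(yx)$ and
\begin{equation}\label{eq:pos}
\tau(a^*a\,bb^*)=\|ab\|_2^2,\qquad a,b\in L^4 .
\end{equation}
The last one shows that $\tau(xy)\ge0$ for positive $x,y\in L^2$.

We consider two types of actions of $G$ on these spaces.
\begin{enumerate}
\item[(a)] $G$ acts on $M$ by trace preserving automorphisms.
\item[(b)] $G$ acts on $(\Omega,\mu)$ preserving the null sets, and on $L^p(\Omega,\mu)$ by
\[
g\xi=(dg_*\mu/d\mu)^{1/p}\,\xi\circ g^{-1}.
\]
\end{enumerate}
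In both cases the actions are isometric. They respect products, adjoints, positivity and the trace on $L^1$. We say that the action has a \emph{gap} if there are no almost invariant vectors in the orthogonal complement of the invariant vectors of $L^2$.

An \emph{$L^p$-valued form on $X$} is a smooth $G$-equivariant form on $\tX$ with values in the Banach space $L^p$. Wedge products use the multiplication of $M$. The form $\phi^*$ is obtained by conjugating $\phi$ and taking adjoints of its coefficients. If $\phi$ is $L^1$-valued, then $\tau(\phi)$ is an ordinary form on the compact manifold $X$, so Stokes' theorem applies to it.

Given a cocycle $b:G\to L^p$, we call a smooth map $f:\tX\to L^p$ \emph{$b$-equivariant} if
\[
f(gx)=gf(x)+b(g).
\]
Then $df$ is an $L^p$-valued form on $X$. Conversely, every closed $L^p$-valued $1$-form on $X$ arises this way. The map $f$ is \emph{harmonic} if $\Delta f=0$, and \emph{pluriharmonic} if $\partial\db f=0$.

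Let $\cL^p$ be the completion of the space of $L^p$-valued functions on $X$ in the norm $(\int_X\|\xi\|_p^p)^{1/p}$. If $D$ is a fundamental domain, this is the $L^p$ space of $L^\infty(D)\bar\otimes M$. The heat kernel $k_t$ of $\Delta$ on $\tX$ is positive, symmetric, $G$-invariant and of total mass one. So
\[
P_t\xi(x)=\int_{\tX}k_t(x,y)\,\xi(y)\,dy
\]
is a positivity preserving contraction semigroup on each $\cL^p$. On $\cL^2$ it is self-adjoint, and as $t\to\infty$ it converges strongly to the orthogonal projection $\Pi$ onto the constant functions. These are the $G$-invariant vectors of $L^2$. Put
\[
R_\epsilon\xi=\int_0^\infty e^{-\epsilon t}P_t\xi\,dt .
\]
For $\epsilon>0$ we have $(\epsilon-\Delta)R_\epsilon\xi=\xi$ as distributions. If $\xi$ is smooth, so is $R_\epsilon\xi$. Indeed, a local parametrix for the scalar operator $\Delta$ gives elliptic regularity for functions with values in any Banach space.

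\begin{lemma}\label{lemma:green}
Suppose that the action has a gap, and let $1<p<\infty$. For type {\rm(b)}, assume also that $L^2$ has no nonzero invariant vector and that $p\in\{2,4\}$.
\begin{enumerate}
\item On $\cL^p$, the operators $P_t$ converge exponentially fast in norm. The limit $\Pi$ takes values in the constants, and it is zero if $L^2$ has no nonzero invariant vector.
\item If $\xi\in\cL^p$ is smooth and $\Pi\xi=0$, then $R_0\xi$ exists and is smooth, and $\Delta R_0\xi=-\xi$.
\item Every cocycle $b:G\to L^p$ has a harmonic $b$-equivariant map $f$, and any two differ by a constant. The map is constant if and only if $b$ is a coboundary. For type {\rm(a)}, one map $f$ serves for all $p$ such that $b$ takes values in $L^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the Poincar\'e inequality to a compact connected domain in $\tX$ that contains $D$ and its translates by a set of generators. Together with the gap, it gives $\|\xi-\Pi\xi\|\le C\|d\xi\|$ on $\cL^2$. Hence $\|P_t-\Pi\|\le e^{-\delta t}$ on $\cL^2$ for some $\delta>0$. For type (a), the operators $P_t-P_{t'}$ have norm at most $2$ on every $\cL^q$. So (1) follows by interpolation and the density of $\cL^2\cap\cL^p$. For type (b), it follows from the pointwise inequality $|P_t\xi|^2\le P_t|\xi|^2$. Statement (2) follows from (1).

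For (3), choose $\chi\in C_c^\infty(\tX)$ whose translates add up to $1$. Then
\[
f_0(x)=\sum_g\chi(g^{-1}x)\,b(g)
\]
is $b$-equivariant. We claim that $\Pi\Delta f_0=0$. Only type (a) needs an argument. Let $p'$ be the conjugate exponent, let $\eta\in\cL^2\cap\cL^{p'}$, and put $v=\Pi\eta$. Then
\[
\int_X\tau(\eta^*\,\Pi\Delta f_0)=\int_X\tau(v^*\Delta f_0)=0,
\]
by the divergence theorem for the $1$-form $\tau(v^*df_0)$. This proves the claim. So $f=f_0+R_0\Delta f_0$ is harmonic, and for type (a) this formula does not involve $p$. The difference of two harmonic $b$-equivariant maps is fixed by $P_t$, so it is constant by (1). Finally, a constant $b$-equivariant map exists exactly when $b$ is a coboundary.
\end{proof}

\section{Consequences of the Hodge--Riemann relations}

For $(1,1)$-forms whose coefficients need not commute, we have
\begin{equation}\label{eq:HR}
\phi\wedge\psi\wedge\omega_{n-2}=\Big(\Lambda\phi\,\Lambda\psi-\sum_{j,k}\phi_{jk}\psi_{kj}\Big)\,\omega_n .
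\end{equation}
On $L^2$-valued $(1,1)$-forms, define a symmetric bilinear form and a norm by
\[
Q(\phi,\psi)=\int_X\tau(\phi\wedge\psi)\wedge\omega_{n-2},\qquad
\|\phi\|^2=\int_X\sum_{j,k}\|\phi_{jk}\|_2^2 .
\]
Then \eqref{eq:HR} gives
\begin{equation}\label{eq:index}
Q(\phi,\phi^*)=\|\Lambda\phi\|^2-\|\phi\|^2 .
\end{equation}

\begin{thm}\label{thm:hodge}
Consider an action of either type. Let $b:G\to L^4$ be a cocycle, and let $f:\tX\to L^4$ be harmonic and $b$-equivariant.
\begin{enumerate}
\item The map $f$ is pluriharmonic.
\item Suppose also that $f=f^*$ and that $L^2$ has no almost invariant vectors. Put
\[
\alpha=\partial f,\qquad \theta=i(\alpha\wedge\alpha^*-\alpha^*\wedge\alpha),\qquad w=R_0\Lambda\theta .
\]
Then $w\ge0$, $\ \alpha\wedge\alpha=0$, and $i\partial\db w=-\theta$.
\end{enumerate}
\end{thm}

By taking real and imaginary parts, we may assume $f=f^*$ in (1) as well. Define $\alpha$ and $\theta$ as in (2), and write $\alpha=\sum a_j\,dz_j$. Then $\alpha^*=\db f$ and $\theta_{jk}=a_ja_k^*+a_k^*a_j$. Put
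\[
\beta=i\partial\db f,\qquad \rho=\sum_{j,k}\beta_{jk}\beta_{jk}^*,\qquad
\xi=\Lambda\theta=\sum_j(a_ja_j^*+a_j^*a_j),\qquad w_\epsilon=R_\epsilon\xi .
\]
Thus $\rho$, $\xi$ and $w_\epsilon$ are positive $L^2$-valued functions on $X$. The theorem will be read off from the following identity, in which every term is nonnegative.

\begin{lemma}\label{lemma:identity}
For $\epsilon>0$,
\begin{equation}\label{eq:key}
\|\theta+i\partial\db w_\epsilon\|^2+\int_X\sum_{j,k}\big\|[a_j,a_k]\big\|_2^2+4\int_X\tau(w_\epsilon\rho)=\|\epsilon w_\epsilon\|^2 .
\end{equation}
If $L^2$ has no almost invariant vectors, this also holds for $\epsilon=0$.
\end{lemma}

\begin{proof}
Let $\gamma=\theta+i\partial\db w_\epsilon$. It is self-adjoint, and $\Lambda\gamma=\xi+\Delta w_\epsilon=\epsilon w_\epsilon$. By \eqref{eq:index},
\[
Q(\gamma,\gamma)=\|\epsilon w_\epsilon\|^2-\|\gamma\|^2 .
\]
We now expand the left side. By Stokes' theorem, $Q(i\partial\db w_\epsilon,i\partial\db w_\epsilon)=0$.

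Next, we have $\partial\alpha=0$, $\db\alpha^*=0$, $\db\alpha=i\beta$ and $\partial\alpha^*=-i\beta$. Therefore
\[
\partial\db(\alpha\wedge\alpha^*)=\beta\wedge\beta,\qquad \partial\db(\alpha^*\wedge\alpha)=-\beta\wedge\beta,
\]
and so $i\partial\db\theta=-2\beta\wedge\beta$. Since $f$ is harmonic, $\Lambda\beta=0$. Thus \eqref{eq:HR} gives $i\partial\db\theta\wedge\omega_{n-2}=2\rho\,\omega_n$. Integrating by parts twice, we obtain
\[
Q(i\partial\db w_\epsilon,\theta)=2\int_X\tau(w_\epsilon\rho).
\]

It remains to find $Q(\theta,\theta)$. Put $c_{jk}=\tau(a_ja_j^*a_ka_k^*)+\tau(a_j^*a_ja_k^*a_k)$. By cyclicity of the trace,
\begin{align*}
\tau(\theta_{jj}\theta_{kk})&=c_{jk}+\|a_ka_j\|_2^2+\|a_ja_k\|_2^2,\\
\tau(\theta_{jk}\theta_{kj})&=c_{jk}+2\re\tau\big(a_ja_k(a_ka_j)^*\big).
\end{align*}
The difference is $\|[a_j,a_k]\|_2^2$. So by \eqref{eq:HR}, $Q(\theta,\theta)$ is the second term of \eqref{eq:key}. When there are no almost invariant vectors, lemma~\ref{lemma:green} allows us to take $\epsilon=0$ throughout.
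\end{proof}

\begin{proof}[Proof of theorem \ref{thm:hodge}]
Part (2) is immediate from \eqref{eq:key} with $\epsilon=0$. For (1), note that $\epsilon w_\epsilon\to\Pi\xi$ in $\cL^2$ as $\epsilon\to0$.

Suppose first that $\Pi\xi=0$. The nonnegative number $\int_X\tau(w_\epsilon\rho)$ increases as $\epsilon$ decreases, and it tends to $0$ by \eqref{eq:key}. So it vanishes. Since the heat kernel is positive, it follows that
\[
\tau\big(\xi(y)\rho(x)\big)=0\qquad\text{for all }x,y\in\tX .
\]
By \eqref{eq:pos}, this gives $\partial f(y)\cdot\beta_{jk}(x)=0$. Apply $\db$ in the variable $y$, and then put $y=x$. We get $\beta_{jk}^*\beta_{jk}=\beta_{kj}\beta_{jk}=0$, so $\beta=0$.

In general, $v=\Pi\xi$ is a positive invariant vector of $L^2$. Its support projection $e\in M$ is invariant. Multiplying \eqref{eq:key} by $\epsilon$ and letting $\epsilon\to0$, we find that $\tau(v\rho)=0$. By \eqref{eq:pos} we have $e\beta=0$, and therefore also $\beta e=0$. The map $f'=(1-e)f(1-e)$ is harmonic, it is equivariant for the cocycle $(1-e)b(1-e)$, and $i\partial\db f'=\beta$. Its function $\xi'$ satisfies
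\[
0\le\xi'\le(1-e)\xi(1-e).
\]
Hence $0\le\Pi\xi'\le(1-e)v(1-e)=0$, and the first case applies to $f'$.
\end{proof}

In particular, the parity test (compare \cite[\S2]{arapura}) holds with these coefficients.

\begin{cor}
Under the hypotheses of lemma~\ref{lemma:green}, $H^1(G,L^4)$ is the direct sum of the space of closed holomorphic $L^4$-valued $1$-forms on $X$ and its conjugate. So its dimension is even or infinite.
\end{cor}

\begin{proof}
By lemma~\ref{lemma:green}, $H^1(G,L^4)$ is the space of forms $df$ with $f$ harmonic and equivariant for some cocycle. By the theorem, $\partial f$ and $\db f$ are closed. Conversely, a primitive of a closed form of pure type is harmonic.
\end{proof}

The theorem fails for every $p>4$. Let $X$ be a compact quotient of the unit ball of $\C^2$, and let $u$ be the harmonic function for the Bergman metric with boundary values $|x_1|^2$. It is not pluriharmonic, since it is nonconstant and invariant under the diagonal torus. We have $|du|=O((1-|x|^2)^{1/2})$, while the volume form has density $(1-|x|^2)^{-3}$. So $du$ is $p$-integrable for $p>4$; compare \cite{pansu}. Therefore
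\begin{equation}\label{eq:example}
x\mapsto\big(u(g^{-1}x)-u(g^{-1}0)\big)_{g\in G}
\end{equation}
is a harmonic map to $\ell^p(G)$, equivariant for a cocycle, which is not pluriharmonic.

\section{Kazhdan groups}

As in \cite{abr} and \cite[\S3]{arapura}, we allow an extension by a kernel whose abelianization has finite rank.

\begin{thm}\label{thm:main}
Let
\begin{equation}\label{eq:ext}
1\to K\to G\to H\to1
\end{equation}
be exact, with $G$ K\"ahler and $(K/[K,K])\otimes\Q$ finite dimensional. Let $H$ act on $(M,\tau)$ by trace preserving automorphisms, and suppose that $H^1(H,L^2)=0$. Then every cocycle $b:H\to L^4\cap L^6$ is a coboundary. More precisely, it is a coboundary in every $L^p$, with $1<p<\infty$, in which it takes values.
\end{thm}

\begin{proof}
The group $H$ is finitely generated, and the coboundary map on $L^2$ is onto the Hilbert space of cocycles. By the open mapping theorem, the action has a gap. We may assume that $b$ is self-adjoint. View it as a cocycle of $G=\pi_1(X)$, and let $f=f^*$ be the harmonic map of lemma~\ref{lemma:green}. It is smooth with values in both $L^4$ and $L^6$. We have to show that it is constant.

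We first remove the invariant vectors. Let $e\in M$ be an invariant projection of finite trace. By H\"older's inequality, $eb$ is a cocycle of $H$ in $L^2$, and so it is a coboundary. Hence its harmonic map $ef$ is constant. Thus $e\,df=0$, and $df\,e=0$ by taking adjoints. The same is then true for the supremum $e_0$ of all such projections. So we may replace $M$ by $(1-e_0)M(1-e_0)$ and $f$ by $(1-e_0)f(1-e_0)$ without changing $df$. The new $L^2$ is a direct summand of the old one, so the hypothesis is preserved. It has no invariant vector $x\ne0$, because a spectral projection of $|x|$ would be a nonzero invariant projection of finite trace. Therefore it has no almost invariant vectors.

Next we check that
\begin{equation}\label{eq:H1G}
H^1(G,L^2)=0 .
\end{equation}
The space $L^2$ has no nonzero finite dimensional subrepresentation. Indeed, if $x_1,\dots,x_r$ were an orthonormal basis of one, then $(\sum x_jx_j^*)^{1/2}$ would be invariant. The image of an equivariant homomorphism $K\to L^2$ spans a finite dimensional subrepresentation, so it is zero. Now \eqref{eq:H1G} follows from the exact sequence
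\[
H^1(H,L^2)\to H^1(G,L^2)\to \mathrm{Hom}(K,L^2)^H .
\]

Let $\alpha$, $\theta$ and $w$ be as in theorem~\ref{thm:hodge}, and let $\xi=\Lambda\theta$. The form $\alpha$ is closed and holomorphic. The function $\xi$ is smooth with values in $L^2$ and in $L^3$, and so is $w=R_0\xi$. Therefore
\[
\eta=w\alpha+\alpha w
\]
is a smooth $(1,0)$-form on $X$ with values in $L^{4/3}$ and in $L^2$. Using $\partial\db w=i\theta$ and $\alpha\wedge\alpha=0$, we find that
\[
\partial\db\eta=i(\theta\wedge\alpha+\alpha\wedge\theta)=-\alpha\wedge\alpha^*\wedge\alpha+\alpha\wedge\alpha^*\wedge\alpha=0 .
\]
Put
\[
u=iR_0\Lambda\db\eta,\qquad \zeta=\eta-\partial u .
\]
By lemma~\ref{lemma:green}, these are also smooth with values in $L^{4/3}$ and in $L^2$. We have $\partial\db\zeta=0$. Since $\Lambda\db\partial u=i\Delta u=\Lambda\db\eta$, we also have $\Lambda\db\zeta=0$.

Regard $\zeta$ as an $L^2$-valued form. As $\partial\db\zeta^*=0$, Stokes' theorem gives
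\[
\int_X\tau\big(\partial\zeta\wedge(\partial\zeta)^*\big)\wedge\omega_{n-2}=0,\qquad Q\big(\db\zeta,(\db\zeta)^*\big)=0 .
\]
The first integral is positive definite on $(2,0)$-forms. The second equals $-\|\db\zeta\|^2$ by \eqref{eq:index}. So $\zeta$ is closed. By \eqref{eq:H1G}, it is the differential of an $L^2$-valued function on $X$. This function is holomorphic, hence harmonic, hence constant. We conclude that $\eta=\partial u$.

Now regard $u$ as $L^{4/3}$-valued, so that $\tau(u\alpha^*)$ is a $1$-form on $X$. Since $d\alpha^*=0$,
\begin{align*}
0=\int_X d\,\tau(iu\alpha^*)\wedge\omega_{n-1}
&=\int_X\tau(i\eta\wedge\alpha^*)\wedge\omega_{n-1}\\
&=\int_X\tau(w\xi)=\int_0^\infty\|P_{t/2}\,\xi\|^2\,dt .
\end{align*}
Therefore $\xi=0$, and $f$ is constant.
\end{proof}

In the next three corollaries, $H$ is as in \eqref{eq:ext}. For instance, it can be any K\"ahler group.

\begin{cor}\label{cor:FLp}
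If $H$ has property {\rm(T)}, then every affine isometric action of $H$ on a space $L^p(\Omega,\mu)$ with $1<p<4$ has a fixed point. In other words, $p_H\ge4$.
\end{cor}

\begin{proof}
Let $c$ be the cocycle of the action. We use the following theorem of Marrakchi and de la Salle \cite[thm 3.3]{ms}. For every $q>p$, there is a measure preserving action of $H$ on a space $\Omega'$, and a function $\varphi\in L^\infty(\Omega')$, such that $b(h)=h\varphi-\varphi$ satisfies $\|b(h)\|_q^q=\|c(h)\|_p^p$ for all $h$.

Take $q=4$. Then $b$ has values in $L^4\cap L^\infty\subset L^6$. By property (T), $H^1(H,L^2(\Omega'))=0$. So $b$ is a coboundary in $L^4$, and $c$ is bounded. A bounded isometric action on a uniformly convex space has a fixed point.
\end{proof}

\begin{cor}\label{cor:schatten}
Let $1<p\le4$.
\begin{enumerate}
\item If $Y$ is an $H$-set and $H^1(H,\ell^2(Y))=0$, then $H^1(H,\ell^p(Y))=0$.
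\item Let $H$ act on $S_p(\cH)$ by conjugation through a unitary representation on $\cH$. If $H^1(H,S_2(\cH))=0$, then $H^1(H,S_p(\cH))=0$.
\end{enumerate}
\end{cor}

\begin{proof}
In both cases $L^p\subset L^4\subset L^6$.
\end{proof}

A Fredholm module over $H$ consists of a unitary representation $\pi$ and a bounded self-adjoint operator $F$, such that $F^2-1$ and the commutators $[\pi(h),F]$ are compact. In the even case there is also a grading, for which $\pi$ is even and $F$ is odd. Puschnigg \cite{puschnigg}, following an idea of Connes, proved the next statement for higher rank lattices and all finite exponents. The deduction from the vanishing of $H^1$ is his.

\begin{cor}
Suppose that $H$ has property {\rm(T)}. A Fredholm module over $H$ whose commutators lie in $S_4$ has the same $K$-homology class as a finite dimensional one. If $H$ is infinite and $\pi$ factors through the reduced $C^*$-algebra, the class is zero.
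\end{cor}

\begin{proof}
The cocycle $F-\pi(h)F\pi(h)^{-1}$ is a coboundary in $S_4$. So $F$ differs by an element of $S_4$ from an operator $F'$ that commutes with $\pi$. We may take $F'$ self-adjoint, and odd in the even case. Its kernel is a finite dimensional subrepresentation. On the complement, $F'$ is a compact perturbation of its sign, which defines a degenerate module. In the last case the kernel is zero, because $H$ is not amenable.
\end{proof}

We also obtain an operator version of Gromov's theorem.

\begin{cor}\label{cor:gromov}
Let $G$ be a nonamenable K\"ahler group with no surface subgroup of finite index. Then every bounded operator on $\ell^2(G)$ that commutes with $G$ modulo $S_4$ is the sum of an element of $S_4$ and an operator that commutes with $G$.
\end{cor}

\begin{proof}
By \cite{gromov,abr}, the first $\ell^2$-Betti number of $G$ vanishes. As $G$ is not amenable, this means that $H^1(G,\ell^2(G))=0$. The space $S_2(\ell^2(G))$ is a multiple of the regular representation. So it has a gap, and each component of a harmonic equivariant map into it is constant. By lemma~\ref{lemma:green}, its $H^1$ vanishes. Now apply corollary~\ref{cor:schatten}.
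\end{proof}

For the ball quotients of the previous section, $H^1(G,\ell^2(G))=0$, while \eqref{eq:example} shows that $H^1(G,\ell^p(G))\neq0$ for all $p>4$. So the exponent $4$ in theorem~\ref{thm:main} is optimal.

We end this section with a Kazhdan group that fails the test of corollary~\ref{cor:FLp}. Let $\Omega=(\{0,1\}^{\mathbb N})^d$, with the uniform probability measure $\mu$. A \emph{brick} is a subset obtained by prescribing a finite prefix in each of the $d$ coordinates. Any two bricks are identified by replacing prefixes. The Brin--Thompson group $V=dV$ consists of the homeomorphisms of $\Omega$ that are piecewise of this form \cite{brin}. By a theorem of Fournier-Facio, Sauer and Schesler \cite{fss}, we can choose $d$ so that $V$ has property (T).

Let $V$ act on $L^3(\Omega,\mu)$ as in (b). For a brick $U\ne\Omega$, put $t_U=\mu(U)^{-1/3}1_U$. Let $A\subset L^3$ be the additive group generated by the $t_U$. We need two observations.
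\begin{enumerate}
\item[(i)] Let $U_1,\dots,U_r$ and $U_1',\dots,U_r'$ be two lists of disjoint bricks, neither of which covers $\Omega$. Then some element of $V$ sends each $t_{U_j}$ to $t_{U'_j}$.
\item[(ii)] If $U$ is cut into eight bricks $U_j$ of equal measure, then $2t_U=\sum t_{U_j}$.
\end{enumerate}
Let $\Gamma$ be the group of affine isometries of $L^3$ generated by $V$ and the translations by $A$. By (i), it is generated by $V$ and a single $t_U$. Every finite dimensional representation of $\Gamma$ has finite image. Indeed, it kills the finitely generated infinite simple group $V$, and then it kills $6t_U$ by (i) and (ii).

\begin{prop}
The group $\Gamma$ has property {\rm(T)}. It is not the quotient of a K\"ahler group by a finitely generated normal subgroup, and no Kazhdan group that maps onto it is K\"ahler.
\end{prop}

There are finitely presented Kazhdan groups that map onto $\Gamma$, by \cite[thm 6.7]{shalom}. The proof of property (T) below is a de Finetti type argument. It reflects the classical fact that there is no stable law of index $3$.

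\begin{proof}
The action of $\Gamma$ on $L^3$ contains nontrivial translations. So the second sentence follows from the first and corollary~\ref{cor:FLp}.

Let $\pi$ be a unitary representation of $\Gamma$, and let $E$ be the projection onto the space of $V$-invariant vectors. For $m\in\Z$, consider the operator $T_m=E\pi(mt_U)E$ on this space. By (i), it does not depend on $U$. We claim that
\begin{equation}\label{eq:mult}
E\,\pi(m_1t_{U_1}+\dots+m_rt_{U_r})\,E=T_{m_1}\cdots T_{m_r}
\end{equation}
for disjoint bricks that do not cover $\Omega$.

Fix a $V$-invariant vector $v$, and put $v_U=\pi(m_rt_U)v$. By (i), the inner product $\langle v_U,v_{U'}\rangle$ is the same for all disjoint $U,U'$ that do not cover $\Omega$. Hence the averages of $v_U$ along an infinite sequence of disjoint bricks converge, and two sequences that are disjoint from each other give the same limit. Call a sequence small if it lies in a brick of measure at most $1/4$. Any two small sequences are both disjoint from a third. So all small sequences give the same limit $v_\infty$. Each element of $V$ carries some small sequence to another by a single prefix replacement. Therefore $v_\infty$ is $V$-invariant, and $v_\infty=Ev_\infty=T_{m_r}v$. Put $a=\sum_{j<r}m_jt_{U_j}$. By (i), the vector $E\pi(a)v_U$ is the same for all bricks $U\subset U_r$. Averaging gives $E\pi(a)v_{U_r}=E\pi(a)T_{m_r}v$, and \eqref{eq:mult} follows by induction.

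By \eqref{eq:mult}, the contraction $T=T_1$ commutes with $T^*=T_{-1}$. By (ii), $T_2=T^8$. The inequality $\|\pi(2t_U)v-v\|\le2\|\pi(t_U)v-v\|$ now shows that
\[
1-\re z^8\le4(1-\re z)
\]
for all $z$ in the spectrum of $T$. For $z=e^{-\sigma+i\phi}$ with $\sigma\ge0$ and $z\to1$, the two sides are asymptotic to $8\sigma+32\phi^2$ and $4\sigma+2\phi^2$. So $1$ is not an accumulation point of the spectrum.

Suppose that $\pi$ has almost invariant vectors. Since $V$ has property (T), they can be chosen $V$-invariant. Then $1$ lies in the spectrum of $T$, so it is an eigenvalue. If $Tv=v$, then $\pi(t_U)v=v$, and $v$ is $\Gamma$-invariant.
\end{proof}

\section{The critical exponent}

The reduction to measure preserving actions in corollary~\ref{cor:FLp} is not available when $p=4$. Here a new kind of action appears. Let
\[
B=\{(z,t)\in\C^2\mid \re t>(\re z)^2\}.
\]
The substitution $t'=2t-z^2$ identifies $B$ with the Siegel domain $\{\re t'>|z|^2\}$, and hence with the unit ball. The affine maps
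\begin{equation}\label{eq:AN}
(z,t)\mapsto(rz+a+ia',\ r^2t+2raz+a^2+ia''),\qquad r>0,\quad a,a',a''\in\R,
\end{equation}
form a solvable group $S$, which acts simply transitively on $B$.

\begin{thm}\label{thm:ball}
Let $G=\pi_1(X)$ act on $(\Omega,\mu)$ as in {\rm(b)}, without almost invariant vectors in $L^2$. Let $b$ be a real valued cocycle in $L^4(\Omega,\mu)$ that is not a coboundary. Then there is an invariant set $\Omega'\subset\Omega$ of positive measure, and a measurable family of nonconstant holomorphic maps
\[
\Phi_s:\tX\to B,\qquad s\in\Omega',
\]
such that $\Phi_{gs}(gx)=c(g,s)\,\Phi_s(x)$ for a cocycle $c:G\times\Omega'\to S$. The affine action on $L^4(\Omega')$ is recovered from $c$: in the coordinates \eqref{eq:AN}, the element $c(g,s)$ has
\[
r=(dg_*\mu/d\mu)^{1/4}(gs),\qquad a=b(g)(gs).
\]
On the complement of $\Omega'$, the cocycle $b$ is a coboundary.
\end{thm}

\begin{proof}
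Let $f$ be the real valued harmonic map of $b$, and let $w$ be as in theorem~\ref{thm:hodge}. Since $f$ is pluriharmonic and $M$ is commutative,
\[
i\partial\db(f^2)=2i\,\partial f\wedge\db f=\theta=-i\partial\db w .
\]
So $f$ and $w+f^2$ are both pluriharmonic. As $\tX$ is simply connected, there are holomorphic maps $Z:\tX\to L^4$ and $W:\tX\to L^2$ with
\[
f=\re Z,\qquad w+f^2=\re W .
\]
Cover $\tX$ by countably many polydiscs on which the Taylor series of $Z$ and $W$ converge absolutely in norm. These series then converge absolutely at almost every $s\in\Omega$. So they define holomorphic functions $Z_s,W_s$ on $\tX$ for almost every $s$. The relations below can be checked on a countable dense subset of $\tX$, so they hold for all $s$ outside an invariant null set.

Let $\Omega'$ be the set of $s$ for which $Z_s$ is not constant. It is invariant. On its complement $f$ is constant, so $b$ is a coboundary there. In particular, $\Omega'$ has positive measure. For $s\in\Omega'$, the function
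\[
w_s=\re W_s-(\re Z_s)^2
\]
is nonnegative, superharmonic and not harmonic. By the minimum principle, it is strictly positive. Thus $\Phi_s=(Z_s,W_s)$ maps $\tX$ into $B$.

With $r$ and $a$ as in the statement, the equivariance of $f$ and $w$ says that
\[
\re Z_{gs}(gx)=r\re Z_s(x)+a,\qquad w_{gs}(gx)=r^2w_s(x).
\]
Hence $\re W_{gs}(gx)=\re\big(r^2W_s(x)+2raZ_s(x)+a^2\big)$. A holomorphic function is determined by its real part up to an imaginary constant. This gives an element $c(g,s)$ of the form \eqref{eq:AN}. The cocycle identity holds because $S$ acts freely on $B$.
\end{proof}

The maps $\Phi_s$ can have rank two. Let $X$ be a compact quotient of the ball. Let $\Omega$ be the set of biholomorphisms $\tX\to B$ modulo $S$, and represent each class $s$ by the map $\Phi_s$ with $\Phi_s(0)=(0,1)$. Then $\Omega$ is a torsor under $U(2)$, and we give it the Haar measure. The function $w_s^2$ is the Poisson kernel of the Bergman metric at the boundary point that $\Phi_s$ sends to infinity. Therefore $r^4$ is the Radon--Nikodym derivative of the action of $G$ on $\Omega$. So the real parts of the first coordinates of the $\Phi_s$ form a nonconstant harmonic map to $L^4(\Omega)$, equivariant for a cocycle. There are no almost invariant vectors in $L^2(\Omega)$, because $S$ is amenable and $G$ is not.

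\begin{cor}
Suppose that $G=\pi_1(X)$ has property {\rm(T)}, and that every bounded holomorphic function on $\tX$ is constant. Then $p_G>4$.
\end{cor}

\begin{proof}
Otherwise $G$ has an unbounded action on a commutative $L^4$ space. By \cite[prop 3.1]{ms}, we can take its linear part to be of type (b), and then we can take its cocycle $b$ to be real. Write $\Omega=\Omega_0\sqcup\Omega_1$, where $\Omega_0$ is the largest support of an invariant vector $v\in L^2$.

On $\Omega_0$ we may replace $\mu$ by the finite invariant measure $|v|^2\mu$. The action is then of type (a), and $L^4\subset L^2$. By property (T) and lemma~\ref{lemma:green}(3), $b$ is a coboundary on $\Omega_0$. So it is not a coboundary on $\Omega_1$. By property (T) again, $L^2(\Omega_1)$ has no almost invariant vectors. The theorem now gives a nonconstant holomorphic map from $\tX$ to the ball, contrary to the hypothesis.
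\end{proof}

We do not know whether the second hypothesis of this corollary can be dropped.

\end{document}
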